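# KPZ universality and its breakdown for nonlinear stochastic heat equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time behaviour of $\log u$, where $\partial_tu=\frac12\partial_x^2u+\sigma(u)\xi$ on $\mathbb R$, $\xi$ is space-time white noise, and $\sigma$ is a fixed Lipschitz function with $\sigma(v)=v+O(v^{1+\alpha})$ at $0$. For compactly supported initial data and every such $\sigma$, the rescaled field $\log u$ converges to the KPZ fixed point. For flat initial data and $\sigma(v)\asymp\min(v,v^\gamma)$, we find three phases. If $\gamma>5/6$, KPZ universality holds. If $1/2<\gamma<5/6$, the almost sure Lyapunov exponent is still $-1/24$, but the fluctuation exponent is $2(1-\gamma)>1/3$. If $\gamma<1/2$, the Lyapunov exponent is zero. We also prove universality in the presence of a reaction term, which answers a question of Khoshnevisan, Kim and Mueller.

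## 1. Introduction

Consider the Itô–Walsh equation
$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\xi,\qquad t>0,\ x\in\mathbb R.\tag{1}$$
The initial function $u_0\ge0$ is bounded, continuous and not identically zero. We always assume:

**(A)** The functions $b,\sigma$ are Lipschitz. For some $\mu\in\mathbb R$ and $\alpha>0$, we have $\sigma(v)=v+O(v^{1+\alpha})$ and $b(v)=\mu v+O(v^{1+\alpha})$ as $v\downarrow0$.

The normalisation $\sigma'(0)=1$ is no restriction. If $\sigma'(0)=\beta\ne0$, then $u(t/\beta^4,x/\beta^2)$ solves (1) with coefficients $b/\beta^4$ and $\sigma/\beta$.

Let $Z$ solve the linear equation with the same noise and the same initial data:
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\xi.\tag{2}$$

For $b=0$ and $u_0\equiv1$, Chen, Khoshnevisan, Nualart and Pu [5] proved that $u(t,\cdot)$ is ergodic at each fixed time, so its spatial averages converge to $1$. Their motivation was intermittency: at large times the average should be carried by rare peaks, while a typical value is tiny. We ask how far apart those peaks are, how small a typical value is, and how it fluctuates.

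### Previous results

For the linear equation, $\log Z(t,x)+t/24$ has Tracy–Widom fluctuations of order $t^{1/3}$. This was proved for delta initial data by Amir, Corwin and Quastel [2]. Convergence to the KPZ fixed point is due to Quastel and Sarkar [18] and Virág [20]. Wu [22] proved convergence to the directed landscape $\mathcal L$ of [10].

For nonlinear $\sigma$ on the line, the best decay results I know assume $b=0$ and $\inf|\sigma(v)/v|>0$. They are upper bounds of the form $\exp(-ct^{1/3})$, for the total mass [3] and for the flat solution on long intervals [14]. Kim and Yi [16] proved laws of large numbers over exponentially long intervals. Chen and Xia [6] proved moment bounds for sublinear $\sigma$.

On the torus, Khoshnevisan, Kim and Mueller [15] coupled (1) to its linearisation when $\inf|\sigma(v)/v|>0$ and $b$ is small. There the fluctuations are Gaussian, by [11]. They asked whether a parallel theory exists on $\mathbb R$, with the directed landscape as the limit. To my knowledge, neither the almost sure Lyapunov exponent nor the order of the fluctuations was known on $\mathbb R$ for any nonlinear $\sigma$ satisfying (A).

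### New results

The coefficients below are fixed, and no parameter is tuned with time. The first theorem needs nothing beyond (A). For example, it covers $\sigma(v)=\sin v$.

**Theorem 1.** Let $b=0$ and let $u_0$ have compact support. Then the family $\{\log u(t,x)-\log Z(t,x)\}_{t>0,\,x\in\mathbb R}$ is tight. For every $\varepsilon>0$, almost surely,
$$\sup_{|x|\le t}|\log u(t,x)-\log Z(t,x)|\le t^\varepsilon\quad\text{for all large }t.$$

For $0\le\gamma<1$, put
$$\lambda=2(1-\gamma),\qquad \theta=\frac1{2\lambda},\qquad \kappa=\frac12+\theta.$$

**Theorem 2.** Assume one of the following.

* **(a)** $b=0$, and $\sigma(v)\ge c\min(v,v^\gamma)$ for $v\ge0$, where $c>0$ and $\frac12<\gamma<1$. Set $\chi=\max\{\lambda,\frac2{3\kappa}\}$.
* **(b)** $\sigma(v)\ge\ell v$ for $v\ge0$, where $\ell>0$, and $\sup_{v>0}b(v)/v<\ell^4/24$. Set $\chi=0$.

Given $K,\varepsilon>0$, there is $c'>0$ such that the following holds for all large $T$. If $u_0\le K$ and $\int_{|y|\le T^{2/3}}u_0\ge\exp(-T^{1/3}\log T)$, then with probability at least $1-T^{-c'}$,
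$$|\log u(t,x)-\mu t-\log Z(t,x)|\le t^{\chi+\varepsilon}\quad\text{for all }t\ge T,\ |x|\le t^{2/3}\log t.$$

In case (a), $\chi<1/3$ exactly when $\gamma>5/6$. In case (b), the constant $1/24$ cannot be increased. To see this, take $\sigma(v)=v$ and $b(v)=\mu\min(v,1)$ with $\mu>1/24$. Then $\mathbb Eu$ grows at most linearly, while $e^{\mu t}Z$ grows exponentially.

Define the rescaled height function
$$h^T(t,x)=2^{1/3}T^{-1/3}\Big[\log u(Tt,2^{1/3}T^{2/3}x)+\big(\tfrac1{24}-\mu\big)Tt\Big].$$

**Corollary 3 (KPZ universality).** The following limits hold in law, locally uniformly on $(0,\infty)\times\mathbb R$.

1. In the setting of Theorem 1, $h^T(t,x)\Rightarrow\mathcal L(0,0;t,x)$.
2. Assume (a) with $\gamma>5/6$, or (b). Let $f\le0$ be continuous and take $u_0(y)=\exp\{2^{-1/3}T^{1/3}f(2^{-1/3}T^{-2/3}y)\}$. Then
$$h^T(t,x)\Rightarrow\sup_y\{f(y)+\mathcal L(0,y;t,x)\},$$
jointly for finitely many $f$.

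In particular, in case 1 and in case 2 with $u_0\equiv1$, respectively,
$$\frac{\log u(t,0)+t/24}{(t/2)^{1/3}}\Rightarrow \mathrm{TW}_{\rm GUE},\qquad
\frac{\log u(t,0)+(\frac1{24}-\mu)t}{t^{1/3}/2}\Rightarrow \mathrm{TW}_{\rm GOE}.$$

The threshold $5/6$ is sharp.

**Theorem 4 (Breakdown of universality).** Let $b=0$, $u_0\equiv1$, and $\sigma(v)\asymp\min(v,v^\gamma)$ on $(0,\infty)$, with $0\le\gamma<1$.

1. The average $\frac1{2t^a}\int_{-t^a}^{t^a}u(t,x)\,dx$ tends to $0$ almost surely if $0<a<\kappa$. It tends to $1$ in $L^2$ if $a>\kappa$.
2. If $\frac12<\gamma<\frac56$, then $\log u(t,0)+t/24=t^{\lambda+o(1)}$ almost surely. No other centering reduces the exponent: for every deterministic $c_t$ and every $\varepsilon>0$,
$$\liminf_{t\to\infty}\mathbb P\big(|\log u(t,0)-c_t|>t^{\lambda-\varepsilon}\big)\ge\tfrac13.$$
3. If $\gamma\le\frac12$, then $\log u(t,0)=-t^{\kappa+o(1)}$ almost surely.

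Part 1 identifies the length at which the ergodic theorem of [5] takes effect. Part 3 shows that the linearisation can give the wrong leading order. For $\sigma=\tanh$, the flat solution decays like $\exp(-t^{3/4+o(1)})$, whereas $Z$ decays like $e^{-t/24}$.

### The idea

Here is a heuristic for the exponents. A peak that survives to time $s$ has width $\sqrt s$. Its height $H$ satisfies $H^{2\gamma}\sqrt s\approx H^2$, so $H\approx s^\theta$. Since the mean is conserved, such peaks are $s^\kappa$ apart. Drawing on one of them raises $\log u(t,0)$ by $s/24$, at a transport cost of $s^{2\kappa}/t$. These balance at $s=t^\lambda$. The two thresholds correspond to $\lambda=1/3$ and $\lambda=1$.

The proof replaces the linear evolution by the nonlinear one, one unit of time at a time, as in Lindeberg's method. Each replacement changes the final logarithm by $O(1)$. The change is negligible once $u$ is small on the region that contributes to the final value. Exact solvability enters only through quoted results about (2).

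## 2. Conventions and quoted results

Write $p_t$ for the heat kernel, $P_t$ for its semigroup, $\mathcal F_t$ for the noise filtration and $\|\cdot\|_k$ for the $L^k(\Omega)$ norm. Let $L\ge1$ be a Lipschitz constant for $b$ and $\sigma$. We may take $\alpha\le1/4$. By (A),
$$|\sigma(v)-v|+|b(v)-\mu v|\le Cv(1\wedge v)^\alpha,\qquad v\ge0.\tag{3}$$

Throughout, $T$ is large and $\delta\in(0,1)$ is a fixed small exponent. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $C_kT^{-k}$ for every $k$. The constants are uniform in deterministic parameters such as times and positions, so polynomially many such events can be intersected. "W.o.p., $E$ implies $E'$" means that $\mathbb P(E\setminus E')$ obeys this bound.

**Basic theory** [17, 19, 21]. Equation (1) has a unique continuous mild solution, and $\sup_x\mathbb E\sup_{t\le T}u(t,x)^k<\infty$. The solution is Markov, is strictly positive for $t>0$, and is nondecreasing in the initial data and in the drift. If $b=0$, then $\mathbb Eu(t)=P_tu_0$.

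**Green's function** [1]. Equation (2) has a positive continuous Green's function $\mathcal Z(s,y;t,x)$. It depends only on the noise in $[s,t]$, and satisfies the superposition and semigroup identities. The process $y\mapsto\mathcal Z(s,y;t,x)/p_{t-s}(x-y)$ is stationary. Hence, if $Z^\flat$ solves (2) from $1$,
$$\int e^{\nu(y-x)}\mathcal Z(s,y;t,x)\,dy\overset d=e^{\nu^2(t-s)/2}Z^\flat(t-s,0).\tag{4}$$

**Tails.** Corwin and Ghosal's bounds [7, Theorem 1.1] and [8, Theorem 1.4] imply that, for $t,k\ge1$,
$$\Big\|\Big(\log\mathcal Z(0,y;t,x)+\tfrac t{24}+\tfrac{(x-y)^2}{2t}\Big)_-\Big\|_k+\Big\|\Big(\log Z^\flat(t,x)+\tfrac t{24}\Big)_+\Big\|_k\le C_kt^{1/3}.\tag{5}$$
For a bounded interval $I$ and $t\ge1$, the inequalities of Jensen and Minkowski then give
$$\log Z(t,x)\ge\log\int_Iu_0-\frac t{24}-\max_{y\in I}\frac{(x-y)^2}{2t}-t^{1/3}\Xi,\qquad\|\Xi\|_k\le C_k.\tag{6}$$

**Scaling limit** [22, Theorems 1.6 and 1.8, Corollary 1.9]. Under the scaling that defines $h^T$ with $\mu=0$, $\log\mathcal Z$ converges in law to $\mathcal L$, locally uniformly in its four variables. Moreover, Corollary 3(2) holds for equation (2).

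## 3. A Harnack inequality in moments

Put $\omega_r(q)=q^{-1/2}+(r-q)^{-1/2}$. This bounds the time-$q$ density of a Brownian bridge of duration $r$. So for $f\ge0$,
$$p_{r-q}(x-y)P_qf(y)\le\omega_r(q)P_rf(x).\tag{7}$$
Define $\mathcal KF(r,x)=\int_0^r\!\int p_{r-q}(x-y)^2F(q,y)\,dy\,dq$. If $J(r,x)=P_rf(x)$, then (7) gives
$$\mathcal K(J^2)\le4\sqrt r\,J^2.\tag{8}$$
The kernel of $\mathcal K^j$ is $r^{j/2-1}p_{r/2}(x)/(2^j\Gamma(j/2))$. For $r\le2$ and $G\ge0$, it follows that $\mathcal K^2G\le C\mathcal KG$. Iteration also gives
$$F\le G+C\mathcal KF\quad\Longrightarrow\quad F\le G+C'\mathcal KG\tag{9}$$
for nonnegative random fields with $\sup\mathbb EF<\infty$.

**Lemma 5.** For $s\ge0$ and $0<r\le2$, let $Q=u(s+r,x)/P_ru(s)(x)$. For $k\ge2$,
$$\mathbb E[Q^k+Q^{-k}\mid\mathcal F_s]\le C_k,\qquad\mathbb E[|Q-1|^k\mid\mathcal F_s]\le C_kr^{k/4}.$$
In particular, $\|\log Q\|_k\le C_kr^{1/4}$. The constants depend only on $k$ and $L$. The same bounds hold if $u$ evolves by (2) after time $s$.

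The proof combines a second-moment bound of the type in [4] with Mueller's stopping-time argument [17].

*Proof.* Compare with the drifts $\pm Lv$. This places $u(s+r)$ between $e^{-Lr}w_-(r)$ and $e^{Lr}w_+(r)$. Each $w=w_\pm$ starts from $u(s)$ and solves $\partial_rw=\frac12\partial_x^2w+\phi w\xi$ for a predictable $\phi$ with $|\phi|\le L$. It suffices to treat such $w$, and this covers (2) as well. Shift time so that $s=0$.

For a stopping time $\tau\le2$, put $F(q,y)=\mathbb E[w(\tau+q,y)^2\mid\mathcal F_\tau]$ and $J(q)=P_qw(\tau)$. The Itô isometry gives $F\le J^2+L^2\mathcal KF$. By (8) and (9), $F\le CJ^2$.

Let $M_q=P_{r-q}w(q)(x)$ for $q\le r$, and keep $M$ constant afterwards. This is a positive continuous martingale, and $Q=M_r/M_0$. By (7) and the bound on $F$,
$$\mathbb E[\langle M\rangle_{\tau+h}-\langle M\rangle_\tau\mid\mathcal F_\tau]\le C\sqrt h\,M_\tau^2.$$

Set $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $M/M_{\tau_j}$ leaves $(\frac12,2)$. On $\{\tau_j<\infty\}$, Doob's inequality gives
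$$\mathbb E[e^{-\Lambda(\tau_{j+1}-\tau_j)}\mid\mathcal F_{\tau_j}]\le C\sqrt h+e^{-\Lambda h}.$$
Choose $h$, and then $\Lambda$, so that the right side is at most $2^{-k-1}$. A finite $\tau_j$ is at most $2$, so
$$\mathbb P(\tau_j<\infty\mid\mathcal F_0)\le e^{2\Lambda}2^{-(k+1)j}.$$
If $\tau_{j+1}=\infty$, then $Q^{\pm1}\le2^{j+1}$. Summing over $j$ proves the first bound.

The second bound follows from the first by the Burkholder–Davis–Gundy inequality, Minkowski's inequality and (8). Finally, $|\log Q|\le|Q-1|(1+Q^{-1})$. ∎

## 4. Linearising one step at a time

Fix a terminal point $(t,x)$. Define
$$X_s=\int u(s,y)\mathcal Z(s,y;t,x)\,dy\quad(0\le s<t),\qquad X_t=u(t,x).$$
Thus $X_0=Z(t,x)$. Call $s\in[0,t)$ a *grid time* if $m=t-s$ is an integer. For such $s$, set
$$D_s=\log X_{s+1}-\log X_s-\mu,\qquad J(q,y)=P_qu(s)(y),$$
$$\zeta(dz)=\mathcal Z(s+1,z;t,x)\,dz,\qquad A=\int J(1,z)\,\zeta(dz).$$
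When $m=1$, $\zeta$ is the point mass at $x$. Let $\mathcal G$ be generated by $\mathcal F_s$ and $\zeta$. Note that $\zeta$ is independent of $\mathcal F_{s+1}$.

Let $\tilde u$ solve (2) from $u(s)$ at time $s$. Then
$$X_s=\int\tilde u(s+1)\,d\zeta,\qquad X_{s+1}=\int u(s+1)\,d\zeta.$$
Lemma 5 and Jensen's inequality for the probability measure $J(1,z)\zeta(dz)/A$ give
$$\mathbb E[(X_s/A)^{\pm k}+(X_{s+1}/A)^{\pm k}\mid\mathcal G]\le C_k.\tag{10}$$
So w.o.p. any two of $A,X_s,X_{s+1}$ are within a factor $T$ of each other. The same argument applies to the fractional step from $0$ to $t-\lfloor t\rfloor$. Summing the steps gives, for $s$ a grid time or $s=t$,
$$\begin{gathered}\|\log X_s-\log Z(t,x)\|_k\le C_k(s+1),\\
|\log X_s-\log Z(t,x)|\le(s+1)\log T\quad\text{w.o.p., if }t\le T.\end{gathered}\tag{11}$$
By (4) and (5), for each $\nu\in\mathbb R$, w.o.p.
$$\int e^{\nu(z-x)}\zeta(dz)\le\exp\Big(\frac{\nu^2(m-1)}2-\frac m{24}+\frac12T^\delta m^{1/3}\Big).\tag{12}$$

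**Lemma 6.** Let $\pi_q(y)=J(q,y)P_{1-q}\zeta(y)/A$, which is a probability density in $y$. Then
$$\mathbb E[(e^{-\mu}X_{s+1}-X_s)^2\mid\mathcal G]\le CA^2\int_0^1\omega_1(q)\int\pi_q(y)\,(1\wedge J(q,y))^{2\alpha}\,dy\,dq.$$

*Proof.* Put $w(r)=e^{-\mu r}u(s+r)-\tilde u(s+r)$. Then $w(0)=0$ and
$$\partial_rw=\tfrac12\partial_x^2w+e^{-\mu r}(b(u)-\mu u)+\big[w+e^{-\mu r}(\sigma(u)-u)\big]\xi.$$
Set
$$F=\mathbb E[w^2\mid\mathcal F_s],\qquad g=J(1\wedge J)^{2\alpha},\qquad G(r)=\int_0^rP_{r-q}g(q)\,dq.$$
By (3) and Lemma 5, both $b(u)-\mu u$ and $\sigma(u)-u$ have conditional second moment at most $CJg$. By Minkowski and Cauchy–Schwarz, the drift term in the mild equation has conditional second moment at most $CJG$. Hence
$$F\le C\big(JG+\mathcal K(Jg)+\mathcal KF\big).$$
By (9), $F\le C(JG+\mathcal K(JG)+\mathcal K(Jg))$. Now (7) and the bound $P_{1-q}G(q)\le G(1)$ give
$$F(1,z)\le CJ(1,z)\int_0^1\omega_1(q)P_{1-q}g(q)(z)\,dq.$$
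To finish, use $\big(\int w(1)\,d\zeta\big)^2\le A\int w(1)^2J(1)^{-1}d\zeta$ and condition on $\mathcal G$. ∎

**Proposition 7.** Let $t\le T$, let $s=t-m$ be a grid time, and let $T^\delta\le R\le\infty$. W.o.p., uniformly in $u_0$, the following three conditions together imply $|D_s|\le1/T$:

* **(i)** $\int_{|y-x|\le2R}u(s,y)\,dy\le e^{-T^\delta}$;
* **(ii)** $\log X_s\ge-\frac m{24}+2T^\delta m^{1/3}-\frac{R^2}{8m}$;
* **(iii)** $U:=\int u(s,y)e^{-|y-x|/T}dy\le e^{T^\delta/4}$.

If $R=\infty$, only (i) needs checking. If $b=0$ and $u_0\le K$, then (iii) holds w.o.p. by Markov's inequality.

*Proof.* Translate so that $x=0$. First let $R<\infty$, and put $\nu=R/(2m)$. Let $B\in\mathcal G$ be the event on which (i) and (iii) hold, (12) holds for $\pm\nu$, and (ii) holds with $TA$ in place of $X_s$. W.o.p. the hypotheses imply $B$. We bound the integral in Lemma 6 on $B$.

For $|y|\le R$, split the integral defining $J$ at distance $2R$ from the origin:
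$$J(q,y)\le q^{-1/2}e^{-T^\delta}+e^{-R^2/4}U\le2q^{-1/2}e^{-T^\delta}.$$
For $|y|>R$, the inequality $1/T\le\nu/2$ gives
$$J(q,y)\le2q^{-1/2}Ue^{|y|/T}\le4q^{-1/2}Ue^{-\nu R/2}\cosh(\nu y).$$
Since $\nu^2m/2-\nu R/2=-R^2/(8m)$, (12) yields
$$\int_{|y|>R}\pi_q\le\frac{4U}{A\sqrt q}\exp\Big(-\frac{R^2}{8m}-\frac m{24}+T^\delta m^{1/3}\Big)\le q^{-1/2}e^{-T^\delta/2}.$$
The left side is at most $1$, so it is also bounded by the right side raised to the power $2\alpha$.

The function $q^{-\alpha}\omega_1(q)$ is integrable. So the bound in Lemma 6 is at most $CA^2e^{-\alpha T^\delta}$ on $B$. For $R=\infty$ the same is true with $B$ the event (i), because then $J\le q^{-1/2}e^{-T^\delta}$ everywhere.

By Chebyshev's inequality, w.o.p. $B$ implies $|e^{-\mu}X_{s+1}-X_s|\le T^{-3}A\le T^{-2}X_s$. ∎

**Lemma 8.** Suppose $u_0\le K$ and $\int_{-T}^Tu_0\ge e^{-T}$. W.o.p., $\log u$ varies by at most $1$ between any two points of $[3,T]\times[-T,T]$ at distance at most $T^{-50}$. In particular, this applies to $Z$.

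*Proof.* By (6), (11) and $\mathbb EZ\le K$, we have $\|\log u(t,x)\|_k\le C_kT^2$ on $[1,2T]\times[-T,T]$.

Take points $(t,x),(t',x')$ at distance $d\le1/16$. Put $h=\sqrt d$, $s=\min(t,t')-h$ and $\Phi(r,y)=P_ru(s)(y)$. By Lemma 5, $\|\log\Phi(r,y)\|_k\le C_kT^2$ for $r\le1$ and $|y|\le T$.

Let $\langle\cdot\rangle$ denote the average in $z$ with weight $u(s,z)p_r(y-z)$. Differentiating the heat kernel and applying Jensen's inequality gives
$$|\nabla\log\Phi(r,y)|\le\frac Cr\Big(1+\Big\langle\frac{(y-z)^2}{4r}\Big\rangle\Big)\le\frac Cr\Big(1+\log\frac{\sqrt2\,\Phi(2r,y)}{\Phi(r,y)}\Big).$$
Integrate along the segment joining the two points, where $h\le r\le2h$. Applying Lemma 5 at its ends gives
$$\|\log u(t,x)-\log u(t',x')\|_k\le C_k(h^{1/4}+T^2d/h)\le C_kT^2d^{1/8}.$$
By Kolmogorov's criterion, w.o.p. the $\frac1{16}$-Hölder seminorm is at most $T^3$ on every unit square. ∎

We will use Lemma 8 through the following *net argument*. Suppose that, on one event of probability at least $1-CT^{-c}$, a bound on $\log u$ or $\log(u/Z)$ holds w.o.p. at each deterministic point of a rectangle in $[T/2,T]\times[-T,T]$. A union bound over a $T^{-50}$-net makes it hold at all points simultaneously, up to an additive constant. The failure probabilities are summable over dyadic $T$.

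## 5. Where the solution is small

The next lemma is a form of the fractional-moment method used in [3].

**Lemma 9.** Let $M$ be a nonnegative continuous martingale with $M_0\le K$ and $d\langle M\rangle_r=\Gamma_r\,dr$. Fix $\eta>0$ and let $s$ be large. Call a time $r$ *slow* if
$$M_r>e^{-3s^\eta}\quad\text{and}\quad\Gamma_r<s^{2\eta-1}M_r^2.$$
If each $r\in[s/2,s]$ is slow with probability at most $\rho$, then
$$\mathbb P\Big(\sup_{r\ge s}M_r>e^{-2s^\eta}\Big)\le2\rho+2e^{-s^\eta}.$$

*Proof.* Let $\tau$ be the first time that $M\le e^{-3s^\eta}$. Outside an event of probability $2\rho$, the slow times in $[s/2,s]$ have measure at most $s/4$. If also $\tau>s$, then $\int_0^s\Gamma/M^2\ge s^{2\eta}/4$.

By Itô's formula, $M_r^{1/2}\exp(\frac18\int_0^r\Gamma/M^2)$, stopped at $\tau$, is a nonnegative local martingale. So the last event has probability at most
$$K^{1/2}\exp\big(\tfrac32s^\eta-\tfrac1{32}s^{2\eta}\big)\le e^{-s^\eta}.$$
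After $\tau$, the probability that $M$ ever exceeds $e^{-2s^\eta}$ is at most $e^{-s^\eta}$, by the maximal inequality. ∎

**Proposition 10.** In the setting of Theorem 1, let $\eta=1/20$. The event
$$E(S)=\Big\{\int u(r,y)\,dy\le e^{-r^\eta}\text{ for all }r\ge S\Big\}$$
has probability at least $1-CS^{-\eta}$.

*Proof.* The total mass $M_r=\int u(r)$ is a martingale with $\Gamma_r=\int\sigma(u(r))^2$. Choose $v_0>0$ such that $\sigma(v)\ge v/2$ on $[0,2v_0]$. For $r\in[s/2,s]$, set
$$h=s^{-1/10},\qquad J=P_hu(r-h),\qquad N=\int J=M_{r-h},\qquad B=\{y:J(y)\le v_0\}.$$
Lemma 5 gives $\mathbb E[(u(r,y)/J(y)-1)^2\mid\mathcal F_{r-h}]\le C\sqrt h$. Also, $\mathbb E\int_{|y|>s^{3/5}}J\le C\exp(-s^{1/5}/4)$. By Markov's inequality, the following all hold outside an event of probability $Cs^{-\eta}$:
$$M_r\le2N,\qquad N\le s^{1/10},\qquad\int_{|y|>s^{3/5}}J\le\tfrac14e^{-3s^\eta},$$
$$\int_BJ^2\,\mathbf 1\{|u(r)/J-1|\le\tfrac12\}\ge\tfrac12\int_BJ^2.$$
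The last inequality gives $\Gamma_r\ge\frac1{32}\int_BJ^2$. Suppose also that $M_r>e^{-3s^\eta}$. There are two cases.

* If $B=\mathbb R$, use the fact that at least half the mass of $J$ lies in $|y|\le s^{3/5}$. Cauchy–Schwarz gives $\int_BJ^2\ge N^2/(8s^{3/5})$.
* Otherwise $J$ exceeds $v_0$ somewhere. It vanishes at infinity and satisfies $|J'|\le N/h$. So $J\in[v_0/2,v_0]$ on an interval of length at least $v_0h/(2N)$, and $\int_BJ^2\ge ch/N\ge cs^{-2/5}N^2$.

In both cases $\Gamma_r\ge cs^{-3/5}M_r^2$, so $r$ is not slow. Apply Lemma 9 with $s=2^jS$ and sum over $j\ge0$. ∎

We next record a standard moment bound (compare [6]). Suppose $b=0$, $u_0\le K$ and $|\sigma(v)|\le Cv^\gamma$. By the Burkholder–Davis–Gundy inequality, $H=\sup_{r\le t,\,y}\|u(r,y)\|_k$ satisfies $H^2\le2K^2+C_k\sqrt t\,H^{2\gamma}$. Hence
$$\|u(t,y)\|_k\le C_k(1+t)^\theta.\tag{13}$$

**Proposition 11.** Let $b=0$, $u_0\le K$ and $\sigma(v)\ge c\min(v,v^\gamma)$, with $0\le\gamma<1$. If $\gamma<\frac12$, assume also that $\sigma(v)\le Cv^\gamma$. For each $a\in(\frac12,\kappa)$ there is $\eta>0$ such that
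$$\mathbb P(u(t,x)>e^{-t^\eta})\le Ct^{1/2-a},\tag{14}$$
and such that the event
$$V_a(S)=\Big\{\int_{|y|\le r^a}u(r,y)\,dy\le e^{-r^\eta}\text{ for all }r\ge S\Big\}$$
has probability at least $1-CS^{-\eta}$.

*Proof.* Apply Lemma 9 to $M_r=P_{4s-r}u(r)(x)$, kept constant after time $4s$. Let $I$ be the interval of radius $s^{1/2+\eta}$ about $x$, and fix $r\in[s/2,s]$.

The contribution of $I^c$ to $M_r$ has mean at most $2K\exp(-s^{2\eta}/8)$. So it is at most $\frac12e^{-3s^\eta}$, except with probability smaller than any power of $s$. If this holds and $M_r>e^{-3s^\eta}$, then Cauchy–Schwarz gives
$$\tfrac14M_r^2\le\Gamma_r\int_I\frac{u(r)^2}{\sigma(u(r))^2}\le C\Gamma_r\int_I(1+u(r))^\lambda.$$
For $r$ to be slow, we therefore need
$$\frac1{|I|}\int_I(1+u(r))^\lambda\ge cs^{1/2-3\eta}.$$

If $\lambda\le1$, the inequalities of Jensen and Markov bound the probability of this by $Cs^{-\theta+6\theta\eta}$.

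If $\lambda>1$, interpolate between $\mathbb Eu\le K$ and (13) with $k$ large. This gives $\mathbb E(1+u(r,y))^\lambda\le Cs^{\theta(\lambda-1)+\eta}$. Since $\theta\lambda=\frac12$, the probability is at most $Cs^{-\theta+4\eta}$.

For small $\eta$, Lemma 9 now yields
$$\mathbb P\Big(\sup_{s\le r\le4s}P_{4s-r}u(r)(x)>e^{-2s^\eta}\Big)\le Cs^{1/2-a-\eta}.$$
Taking $r=4s=t$ proves (14).

For $r\in[s,2s]$ and $|z|\le\sqrt s$, we have $p_{4s-r}(z)\ge cs^{-1/2}$. Cover $\{|y|\le(2s)^a\}$ by $Cs^{a-1/2}$ intervals of radius $\sqrt s$. Outside an event of probability $Cs^{-\eta}$, its mass is then at most $Cs^ae^{-2s^\eta}\le e^{-r^\eta}$ for all $r\in[s,2s]$. Sum over $s=2^jS$. ∎

With a reaction term we need an exponential rate. The following argument is a coupling version of the noise comparison principles of [9, 13].

**Proposition 12.** Assume (b) of Theorem 2 and $u_0\le K$. There is $c>0$ such that, for fixed $\varepsilon>0$ and $T^\varepsilon\le s\le T$, w.o.p.
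$$\int_{|y|\le T^3}u(s,y)\,dy\le e^{-cs}.$$

*Proof.* Let $\bar b=\sup b(v)/v$. By comparison, $u(t)\le Ke^{\bar bt}w(t)$. Here $w(0)=1$ and $\partial_tw=\frac12\partial_x^2w+\phi w\xi$, with $\phi$ predictable and $\ell\le\phi\le L$.

Take an independent white noise $\xi'$. Put $\rho=\ell/\phi$ and
$$\xi_1=\rho\xi+\sqrt{1-\rho^2}\,\xi',\qquad\xi_2=\sqrt{1-\rho^2}\,\xi-\rho\xi'.$$
By Lévy's characterisation, these are independent white noises in the enlarged filtration. Moreover, $\phi\xi=\ell\xi_1+\sqrt{\phi^2-\ell^2}\,\xi_2$.

Condition the mild equation for $w$ on $\xi_1$. The $\xi_2$-integral vanishes, and the conditional expectation passes inside the $\xi_1$-integral. Both facts follow by testing against $\xi_1$-measurable variables written as stochastic integrals. Thus $Y=\mathbb E[w\mid\xi_1]$ solves
$$\partial_tY=\tfrac12\partial_x^2Y+\ell Y\xi_1,\qquad Y(0)=1.$$
So $Y$ has the law of $(t,y)\mapsto Z^\flat(\ell^4t,\ell^2y)$.

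By (5) and Lemma 8, applied with $T^3$ in place of $T$, w.o.p. $\log Y(s,y)\le-\ell^4s/24+\sqrt s$ for all $|y|\le T^3$. By the conditional Markov inequality, w.o.p. the integral of $w(s)$ over this interval is at most $e^{\sqrt s}$ times that of $Y(s)$. The claim follows because $\bar b<\ell^4/24$. ∎

## 6. Proofs of universality

**Proof of Theorem 1.** Let $M_s=\int u(s)$. Then $J(q,y)\le q^{-1/2}M_s$, and
$$|D_s|\le|X_{s+1}-X_s|\,(X_s^{-1}+X_{s+1}^{-1}).$$
So Lemma 6 and (10) give $\mathbb E[|D_s|\mid\mathcal G]\le CM_s^\alpha$. Use (11) up to the first grid time after $S$, and this estimate afterwards. Uniformly in $(t,x)$,
$$\mathbb E\big[|\log u(t,x)-\log Z(t,x)|;\,E(S)\big]\le C(S+2)+C\sum_{j\ge0}e^{-\alpha j^\eta}.$$
Since $\mathbb P(E(S))\to1$, the family is tight.

Now let $t\in[T/2,T]$, $|x|\le T$ and $S=T^{\varepsilon/2}$, with $\varepsilon<1$. On $E(S)$, Proposition 7 applies to all grid times $s\ge S$, with $R=\infty$ and $\delta=\eta\varepsilon/2$. Together with (11), this shows that w.o.p. $E(S)$ implies
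$$|\log u(t,x)-\log Z(t,x)|\le(S+2)\log T+1.$$
The net argument and the Borel–Cantelli lemma finish the proof. ∎

**Proof of Theorem 2.** The hypothesis on $u_0$ remains true when $T$ increases. By the net argument, it suffices to treat a deterministic point with $t\in[T/2,T]$ and $|x|\le T^{2/3}\log T$. Fix $\chi'$ with $\chi<\chi'<\min(1,\chi+\varepsilon)$, and put $S=T^{\chi'}$.

By (6) and (11), w.o.p. every grid time satisfies
$$\log X_s\ge-\frac t{24}-T^{1/3+\delta}-(s+1)\log T.$$
For $s\ge S$, condition (ii) of Proposition 7 therefore holds as soon as
$$\frac{R^2}{8T}\ge3T^{1/3+\delta}+2s\log T.\tag{15}$$

*Case (a).* Since $\lambda=1/(2\kappa-1)$, we can choose $a\in(1,\kappa)$ with
$$a\chi'>\tfrac23,\qquad(2a-1)\chi'>1.$$
For $s\ge S$, take $R=s^a/3$. These two inequalities give (15) when $\delta$ is small. The first also gives $|x|\le R$. Hence (i) holds on $V_a(S)$ when $\delta\le\eta\chi'$. Condition (iii) holds w.o.p.

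*Case (b).* Take $R=T^2$, so that (15) holds. For $\delta<\chi'$, Proposition 12 gives (i) w.o.p. It also gives (iii), because the contribution of $|y|>T^3$ to $U$ has mean at most $CTe^{LT-T^2}$.

Thus w.o.p., on the event $V_a(S)$ in case (a),
$$\sum_{\text{grid times }s\ge S}|D_s|\le1.\tag{16}$$
With (11), this gives $|\log u(t,x)-\mu t-\log Z(t,x)|\le CS\log T$, as required. ∎

**Proof of Corollary 3.** Theorems 1 and 2 show that $h^T$ differs from the rescaled $\log Z$ by $o(1)$ in probability, locally uniformly. Part 2 now follows from [22].

For part 1, the quantity $\log Z(t,x)-\log\int u_0$ lies between the minimum and maximum of $\log\mathcal Z(0,y;t,x)$ over the support of $u_0$. That support shrinks to $\{0\}$ under the scaling, so [22] applies again.

Finally, $\mathcal L(0,0;1,0)$ has law $\mathrm{TW}_{\rm GUE}$, and $\sup_y\mathcal L(0,y;1,0)$ has law $2^{-2/3}\mathrm{TW}_{\rm GOE}$ by [12]. ∎

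## 7. Proof of Theorem 4

Throughout this section we work under the hypotheses of Theorem 4. We first show that mass survives within distance $S^{\kappa+o(1)}$ of the origin up to time $S$.

**Lemma 13.** Let $a>\kappa$ and $N=S^a$. For some $c>0$,
$$\operatorname{Var}\Big(\frac1{2N}\int_{-N}^Nu(S,y)\,dy\Big)\le CS^{-c}.$$
There is an event $W_a(S)$ of probability at least $1-CS^{-c}$ with the following property. For each $s\le S$, w.o.p. in $S$, it implies $\int_{|y|\le2N}u(s,y)\,dy\ge1$.

*Proof.* Split according to the event in (14), with the exponent there close to $\kappa$. Hölder's inequality and (13) give, for every $\varepsilon>0$,
$$\mathbb E\,\sigma(u(r,y))^2\le C(1+r)^{2\gamma\theta-\theta+\varepsilon}=C(1+r)^{\kappa-1+\varepsilon}.$$
The martingale $M_r=\int u(r,y)P_{S-r}\mathbf 1_{[-N,N]}(y)\,dy$ starts at $2N$. The last bound shows that $\mathbb E\langle M\rangle_S\le CNS^{\kappa+\varepsilon}$, which proves the variance estimate.

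Take $W_a(S)=\{\inf_{r\le S}M_r\ge N\}$ and apply Doob's inequality. The contribution of $|y|>2N$ to $M_s$ has mean at most $4Ne^{-N^2/(2S)}$. Since $a>\frac12$, it is at most $1$ w.o.p. ∎

**Lemma 14.** Let $t\le T$ and let $s=t-m$ be a grid time. Each of the following holds w.o.p.

**(a)** For a given bounded interval $I$,
$$\log u(t,x)\ge\log\Big(1\wedge\int_Iu(s)\Big)-\frac m{24}-\max_{y\in I}\frac{(x-y)^2}{2m}-4T^\delta m^{1/3}.$$

**(b)** We have
$$X_s\le e^{-m/24+T^\delta m^{1/3}}\int_{|y-x|\le2T}u(s,y)e^{-(x-y)^2/(2m)}dy+e^{-T}.$$

**(c)** If $m\ge T^{2\delta}$ and $\int_{|y-x|\le8m}u(r,y)\,dy\le e^{-T^\delta}$ for all $r\in[s,t]$, then
$$\log u(t,x)\le-\frac m{24}+3T^\delta m^{1/3}.$$

*Proof.* (a) Condition on $\mathcal F_s$. Choose a continuous $w_0$ with $0\le w_0\le u(s)\mathbf 1_I$ and total mass $e^{-2T^\delta}(1\wedge\int_Iu(s))$. Let $w$ solve (1) from $w_0$ at time $s$. By comparison, $u\ge w$.

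By Markov's inequality, w.o.p. the mass of $w$ is at most $e^{-T^\delta}$ at every grid time. Proposition 7 with $R=\infty$ shows that $\log w(t,x)$ is within $1$ of the logarithm of the linear solution from $w_0$. Now apply (6).

(b) Take $x=0$. W.o.p. $X_s\le TA$, and $A=\int u(s,y)P_1\zeta(y)\,dy$. The region $|y|>2T$ contributes at most $2e^{-2T}$ to $\mathbb EA$. So w.o.p. it contributes at most $e^{-T}/T$ to $A$.

For $|y|\le2T$, let $j$ be a nearest integer and put $\nu=j/m$. Use $p_1(y-z)\le e^{\nu^2/2+\nu(z-y)}$, and apply (12) to these $O(T)$ values of $\nu$. This gives
$$P_1\zeta(y)\le\exp\Big(\frac{(y-j)^2-y^2}{2m}-\frac m{24}+\frac12T^\delta m^{1/3}\Big),$$
which proves (b).

(c) Apply Proposition 7 with $R=4m$ at each grid time $r\ge s$. The right side of condition (ii) is at most $2T^\delta m^{1/3}-2m\le-m$. So if $X_r\ge e^{-m}$, then $X_{r+1}\le e^{1/T}X_r$. Otherwise, (10) gives $X_{r+1}\le Te^{-m}$.

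Iterating, $u(t,x)\le e\max(X_s,Te^{-m})$. By (b) and Markov's inequality, w.o.p. $\log X_s\le-m/24+2T^\delta m^{1/3}$. ∎

**Part 1.** For $a<\kappa$, use Proposition 11 with an exponent in $(\max(a,\frac12),\kappa)$. For $a>\kappa$, use Lemma 13.

**Part 3.** Here $\kappa\le1$. Let $t\in[T/2,T]$.

For the upper bound, take $\frac12<a'<a<\kappa$ and $m=\lfloor T^{a'}\rfloor$. On $V_a(T/4)$, the hypotheses of Lemma 14(c) hold at $x=0$ when $\delta$ is small. They give $\log u(t,0)\le-m/48$ w.o.p.

For the lower bound, take $a>\kappa$, $m=\lfloor\min(T^a,t)\rfloor$ and $I=[-2T^a,2T^a]$. On $W_a(T)$, Lemma 14(a) gives $\log u(t,0)\ge-CT^{\max(a,2a-1)}$ w.o.p.

Apply the net argument and let the exponents tend to $\kappa$.

**Part 2: the size of the correction.** Here $1<\kappa<2$ and $\chi=\lambda\in(\frac13,1)$. The upper bound follows from Theorem 2, together with (5) and the net argument for $Z^\flat$.

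For the lower bound, fix $\lambda'\in(\frac13,\lambda)$ and choose $a>\kappa$ with $(2a-1)\lambda'<1$. Let $t\in[T/2,T]$ and $S=T^{\lambda'}$. Let $s$ be the grid time in $(S-1,S]$, and take $I=[-2S^a,2S^a]$. On $W_a(S)$, Lemma 14(a) with small $\delta$ gives, w.o.p.,
$$\log u(t,0)+\frac t{24}\ge\frac s{24}-\frac{8S^{2a}}T-4T^{1/3+\delta}\ge\frac S{48}.$$
Apply the net argument and let $\lambda'\uparrow\lambda$.

**Part 2: no centering helps.** We show that the value at the origin is fed by distant mass, so that moving towards this mass raises $\log u$ substantially.

Take $T=t$ and a small $\varepsilon'>0$. Let $s_1$ and $s_2$ be the first grid times after $t^{\lambda-\varepsilon'}$ and $t^{\lambda+\varepsilon'}$. Put
$$a=\kappa-\varepsilon',\qquad d=\tfrac12s_1^a,\qquad m=t-s_2,\qquad n_j=\int_j^{j+1}u(s_2,y)\,dy.$$
Since $2\kappa\lambda=1+\lambda$, for small $\varepsilon'$ we have $s_2\ll d\ll t$ and $d^2/t=t^{\lambda-O(\varepsilon')}$. Choose $\delta$ small, and write $e_t$ for any term of size $O(t^{1/3+\delta})$. The following statements hold with probability tending to $1$.

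First, by the lower bound just proved,
$$\log u(t,0)\ge-t/24+t^{\lambda-\varepsilon'/2}.\tag{17}$$

Second, (16) gives $u(t,0)\le eX_{s_2}$, and Markov's inequality gives $n_j\le t^2$ for all $|j|\le3t$. Apply Lemma 14(b), where the term $e^{-t}$ is negligible by (17). It yields an integer $j$ with $|j|\le3t$ and
$$\log u(t,0)\le\log(1\wedge n_j)-\frac m{24}-\frac{j^2}{2m}+e_t.\tag{18}$$

Third, on $V_a(s_1)$ we may apply Lemma 14(c) between times $s_1$ and $s_2$, at each point $|y|\le d+1$. With Lemma 8, this gives
$$\log n_i\le-(s_2-s_1)/24+e_t\qquad\text{for all }|i|\le d.$$
If $|j|\le d$, then (18) would give $\log u(t,0)\le-t/24+s_1/24+e_t$, contradicting (17). Hence $|j|>d$.

Finally, Lemma 14(a) holds simultaneously for $x=\pm d$ and all intervals $[i,i+1]$ with $|i|\le3t$. Use it with $i=j$ and $x=d\operatorname{sgn}j$, and subtract (18):
$$\max_\pm\log u(t,\pm d)-\log u(t,0)\ge\frac{j^2-(|j|-d)^2}{2m}-e_t\ge\frac{d^2}{2t}-e_t.$$
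When $\varepsilon'$ and $\delta$ are small, this exceeds $2t^{\lambda-\varepsilon}$.

So, with probability tending to $1$, at least one of $\log u(t,-d)$, $\log u(t,0)$ and $\log u(t,d)$ lies farther than $t^{\lambda-\varepsilon}$ from $c_t$. By spatial stationarity [5], these three variables have the same law. This proves Theorem 4. ∎

## 8. What remains open

Theorem 4 identifies the exponents for $\gamma<5/6$, but not the limit laws. At $\gamma=5/6$, Theorem 2 gives $|\log u(t,0)+t/24|\le t^{1/3+o(1)}$, and does not decide whether the limit is Tracy–Widom. At $\gamma=1/2$, the value of the Lyapunov exponent is not determined here.
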